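\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\B}{{\bf B}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{condition}{Conditions}

\title{Equilibria that do not minimize a definable potential are unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Must an equilibrium of Newton's equation be unstable if it is not a local minimum of the potential? The answer is no for smooth potentials, and the general positive results assume analyticity or polynomial boundedness. We show that the answer is yes for potentials definable in any o-minimal structure, including infinitely flat ones. The potential need only be Lipschitz, and the motion may be subject to definable constraints and impacts. The proof constructs a strongly monotone vector field tangent to a given definable stratification. It also shows that billiard trajectories cannot be trapped near any point of a definable set.
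\end{abstract}

\section{Introduction}
By the Lagrange--Dirichlet theorem, a strict local minimum of a potential $U$ is a stable equilibrium of $\ddot x=-\nabla U(x)$. General converse statements rest on two ingredients: a hypothesis that keeps $U$ from oscillating, and a vector field that certifies escape.

\paragraph{Tameness.}
Smoothness is not enough. In the example $U(x)=e^{-1/x^2}\cos(1/x)$ of Painlev\'e and Wintner \cite{Wintner}, the origin is stable but is not a local minimum. Arnold asked for a proof of instability when $U$ is analytic \cite[Problem 1971-4]{Arnold}. After many partial results, such as \cite{KP}, Palamodov \cite{Pal} treated analytic potentials at points that are not local minima. Non-strict minima were studied in \cite{LP,BMP}. The recent preprint \cite{Pre} addresses the full converse for locally definable potentials, working with polynomially bounded o-minimal structures. Such structures contain no infinitely flat functions. The counterexample above is both flat and oscillating, so it is natural to ask whether flatness alone can stabilize an equilibrium. General o-minimal structures, which allow flatness and forbid oscillation, are the setting for this question.

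\paragraph{Monotone vector fields.}
The standard certificate goes back to Chetaev \cite{Chetaev}. Suppose that a vector field $V$ satisfies
$$\ip{DV(x)u}{u}\ge c|u|^2\qquad\textrm{and}\qquad \ip{V(x)}{\nabla U(x)}<0$$
on the region $\{U<0\}$. Then $\ip{V(x)}{\dot x}$ increases along motions of negative energy, which forces them out. Palamodov obtains his field from a resolution of singularities. That tool is not available in a general o-minimal structure, and neither are Lipschitz stratifications \cite{NV}.

\bigskip
In this paper we construct such a field in every o-minimal structure. It can be made tangent to any definable stratification, and so it also applies to nonsmooth potentials and to systems with unilateral constraints \cite{LW}.

\begin{theorem}[Informal]
Let $U$ be a locally Lipschitz potential and $Q$ a closed constraint set, both definable in an o-minimal structure, with $0\in Q$ and $U(0)=0$. There is a ball around the origin that every frictionless motion in $Q$ of negative energy leaves in finite time. Hence an equilibrium that is not a local minimum of $U$ on $Q$ is unstable.
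\end{theorem}

To our knowledge, this is new both for smooth potentials outside polynomially bounded structures and for nonsmooth or constrained systems. We do not treat non-strict local minima.

The proof has two parts. First, when finitely many points tend to the origin along definable curves, their velocities resemble a dilation at every scale. We make this uniform by following a definable curve of nearly worst configurations, a device used to prove semismoothness of tame maps in \cite{BDL,DD}. Second, we pass from boundedly many points to a vector field. This part adapts the stopping-time induction of Fefferman and Shvartsman for Lipschitz selections \cite{FS}. The new difficulty is that the rates of dilation are unbounded, so the field is not Lipschitz and only a one-sided bound on its derivative survives.

\section{Notation and preliminaries}
This section fixes the notion of motion and lists the facts about definable sets that we need.

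\subsection{Variational analysis}
We write $|\cdot|$ for the Euclidean and operator norms, and $\B_r(x)$ for a closed ball, with $\B_r=\B_r(0)$. A $k$-disc is a closed ball in a $k$-dimensional affine subspace. The symbols $\partial_CU$ and $N_Q$ denote the Clarke subdifferential and the Clarke normal cone, as in \cite{RW}. For a $C^1$ manifold $M$, we let $T_M(x)$ be its tangent space and $\nabla_MU(x)\in T_M(x)$ the gradient of $U|_M$.

A {\em motion} is a Lipschitz curve $x\colon[0,T]\to Q$ whose velocity has bounded variation and satisfies
\begin{equation}\label{eq:motion}
d\dot x=-g(t)\,dt-\nu(t)\,dm(t).
\end{equation}
Here $g(t)\in\partial_CU(x(t))$ is measurable, $m$ is a finite nonnegative measure, and $\nu(t)\in N_Q(x(t))$ is $m$-integrable. The motion has {\em energy at most $e$} if $\frac12|\dot x|^2+U(x)\le e$ almost everywhere. No further impact law is imposed. When $Q=\R^n$ and $U$ is $C^1$, the motions are the solutions of Newton's equation.

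\subsection{O-minimal geometry}
We fix an o-minimal expansion of the real field and refer to \cite{DM} for background, including definable choice. Every such structure has an o-minimal expansion that defines the exponential \cite{Spe}. We therefore assume throughout that $\exp$ and $\log$ are definable. A function on $(0,1)$ is called {\em integrable} if it is finite and integrable on some interval $(0,\epsilon)$.

\begin{lemma}[Curves]\label{lem:curves}
A definable function $f\colon(0,1)\to\R$ is $C^1$, monotone and of constant sign near $0$. If $f$ is bounded, then $|\dot f|$ is integrable. If $\theta\ge0$ is definable and integrable, then $t\theta(t)\to0$ as $t\searrow0$, and $\dot f\ge\theta$ near $0$ whenever $f(t)\to-\infty$.
\end{lemma}
\begin{proof}
The first claim is the monotonicity theorem, and the second follows from it. The function $t\theta(t)$ has a limit, which integrability forces to be zero. The function $\dot f-\theta$ has constant sign near $0$, and its integral is $+\infty$.
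\end{proof}

The next result is \cite[Proposition 4]{BDLS}, applied to $U$ and to the indicator function of $Q$ and followed by a common refinement.

\begin{theorem}[Projection formula]\label{thm:proj}
Let $U\colon\R^n\to\R$ be locally Lipschitz and definable, and let $Q$ be closed and definable. There is a finite partition of $\R^n$ into definable $C^1$ manifolds, one of which is $\{0\}$, such that $U$ is $C^1$ on each manifold $M$ and
$$\ip{g}{v}=\ip{\nabla_MU(x)}{v},\qquad \ip{\nu}{v}=0$$
for all $x\in M\cap Q$, $v\in T_M(x)$, $g\in\partial_CU(x)$ and $\nu\in N_Q(x)$.
\end{theorem}

\section{Main results}
Let $K\colon\R^n\rightrightarrows\R^n$ be a set-valued map. We think of $K(x)$ as the set of velocities permitted at $x$.

\begin{assumption}\label{ass}
The map $K$ is definable and has the following two properties.
\begin{enumerate}
\item {\bf (Convexity)} Each $K(x)$ is a nonempty closed convex cone.
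\item {\bf (Curves)} If $\gamma$ is a definable curve and $\gamma(t)\to0$ as $t\searrow0$, then $\dot\gamma(t)\in K(\gamma(t))$ for all small $t>0$.
\end{enumerate}
\end{assumption}

For example, the tangent spaces of a definable stratification satisfy Assumption~\ref{ass}. We seek a strongly monotone selection of $K$, and we begin with selections on finite sets.

Fix $t>0$. A {\em configuration} is a finite list of points in $\B_t$ and of scales in $(0,t]$; repetitions are allowed. An {\em assignment} attaches a velocity $v(x)\in\R^n$ to each point and a rate $\lambda(\delta)\in\R$ to each scale. Put $h(q)=1+|\log q|$.

\begin{condition}
An assignment is {\em compatible} if it satisfies the following.
\begin{enumerate}
\item\label{c1} {\bf (Feasibility)} $v(x)\in K(x)$.
\item\label{c2} {\bf (Dilation)} $|v(x)-v(y)-\lambda(\delta)(x-y)|\le\delta$ whenever $|x-y|\le\delta$.
\item\label{c3} {\bf (Rates)} $-1\le\lambda(\delta')-\lambda(\delta)\le h(\delta/\delta')^2$ whenever $\delta'\le\delta$.
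\end{enumerate}
\end{condition}

\paragraph{Dilation and rates.}
Condition~\ref{c2} says that, at scale $\delta$, the velocities agree with a dilation of rate $\lambda(\delta)$ up to an error of order one in the rate. Condition~\ref{c3} says that smaller scales expand essentially at least as fast as larger ones, but not much faster. The exponent $2$ is used in Step 4 below.

\paragraph{Depth.}
A compatible assignment has {\em depth $0$}. It has {\em depth $m+1$} if, whichever point or scale is appended to the configuration, it extends to an assignment of depth $m$. Induction on $m$ shows that deleting entries preserves depth, and that depth $m+1$ implies depth $m$. If the sets $K(x)$ are convex, then so is the set of assignments of depth $m$ on a given configuration.

\subsection{From curves to finite configurations}

\begin{lemma}[Fast dilations]\label{lem:depth}
Suppose that Assumption~\ref{ass} holds and fix $m$. There are numbers $\lambda_t$, tending to $+\infty$ as $t\searrow0$, with the following property. For all small $t$, the assignment $v(0)=0$, $\lambda(t)=\lambda_t$ on the configuration $(0;t)$ has depth $m$.
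\end{lemma}
\begin{proof}
For an assignment $\alpha$ on a configuration $c$, set
$$N_m(t,c,\alpha)=\inf\{\theta>0:\alpha/\theta\textrm{ has depth }m\}.$$
This function is definable. The zero assignment has every depth, so by convexity $\alpha/\theta$ has depth $m$ for every $\theta>N_m$. A definable curve of configurations $c(t)$ carries the assignment $\alpha(t)$ given by $v=\dot x$ and $\lambda=\dot\delta/\delta$. We claim that $N_m(t,c(t),\alpha(t))$ is integrable for every such curve.

Let $m=0$. Condition~\ref{c1} holds by Assumption~\ref{ass}. If $|x-y|\le\delta$ near $t=0$, then by Lemma~\ref{lem:curves}
$$\frac{d}{dt}\,\frac{x-y}{\delta}=\frac{v(x)-v(y)-\lambda(\delta)(x-y)}{\delta}$$
has integrable norm. If $\delta'\le\delta$ near $t=0$, put $H=h(\delta/\delta')$, so that $\lambda(\delta')-\lambda(\delta)=-\dot H$. Since $1/H$ is bounded, $|\dot H|/H^2$ is integrable. Moreover, either $H$ is bounded and $|\dot H|$ is integrable, or $H\to+\infty$ and $-\dot H\ge0$. This proves the claim for $m=0$.

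Assume the claim for $m$. For a point or scale $b$, let $M(t,b)$ be the infimum of $N_m$ over the extensions of $\alpha(t)$ to $(c(t),b)$. Then $N_{m+1}(t,c(t),\alpha(t))\le\bar M(t):=\sup_bM(t,b)$. Definable choice gives a curve $b(t)$ with
$$M(t,b(t))\ge\min\{\bar M(t),1/t\}-1.$$
The left side is integrable, by the claim for the curve $(c(t),b(t))$. Hence $\bar M(t)<1/t$ near $0$, and $\bar M$ is integrable. This completes the induction.

Finally take $c(t)=(0;t)$ and $\theta(t)=N_m(t,c(t),\alpha(t))+1$. The rate $\lambda_t=1/(t\theta(t))$ tends to infinity by Lemma~\ref{lem:curves}.
\end{proof}

\subsection{From finite configurations to vector fields}
The next theorem does not use definability. Only the case $k=0$ is needed later; the other cases serve the induction. Set $R=20n$.

\begin{theorem}[One-sided selection]\label{thm:sel}
For each $k\in\{0,\dots,n\}$ there are constants $m_k$ and $C_k$, depending only on $n$, with the following property. Let $K$ have convex values, let $\B_\ell(x_0)\subset\B_t$, and let $\lambda_0\in\R$. Suppose that every point of some $k$-disc of radius $R\ell$ and center $v_0$ is the velocity of an assignment of depth $m_k$ on $(x_0;\ell)$ whose rate is within $1$ of $\lambda_0$. Then for every finite set $E\subset\B_{\ell/4}(x_0)$ there is a smooth map $W\colon\B_{\ell/4}(x_0)\to\R^n$ such that
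$$v_0+\lambda_0(x-x_0)+W(x)\in K(x)\qquad\forall x\in E,$$
and such that, for all $x,x'$ and all unit vectors $u$,
\begin{equation}\label{eq:goal}
|W(x)|\le C_k\ell,\qquad |W(x)-W(x')|\le C_k\ell^{1/4}|x-x'|^{3/4},\qquad \ip{DW(x)u}{u}\ge-C_k.
\end{equation}
\end{theorem}

\begin{proof}
We use downward induction on $k$, with $m_n=1$ and $m_k=m_{k+1}+11$. Subtract $v_0+\lambda_0(x-x_0)$ from all velocities and $\lambda_0$ from all rates. Then translate the points, and divide points, scales and velocities by $\ell$. These operations preserve the conditions once $K$ is transformed accordingly. We may thus assume $x_0=v_0=0$, $\lambda_0=0$ and $\ell=1$. Put $\Omega=\B_{1/2}$. The letter $C$ denotes positive constants depending only on $n$.

\step{Step 1: discs of velocities.}
Let $e_1,\dots,e_k$ be an orthonormal basis for the span of the given disc. Append $y\in\Omega$ to the assignments with velocities $\pm Re_i$. By condition~\ref{c2}, the resulting velocities $w_i^\pm$ at $y$ satisfy $|w_i^\pm\mp Re_i|\le2$. Let $o_y$ be their average and put $g_i=(w_i^+-w_i^-)/2$. Then $|o_y|\le2$ and $|\sum_ic_ig_i|\ge R|c|/2$ for all $c\in\R^k$. Set
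$$T_y={\rm span}\{g_1,\dots,g_k\},\qquad F_y=o_y+T_y.$$
The convex hull of the $w_i^\pm$ contains $o_y+k^{-1}\sum_ic_ig_i$ whenever all $|c_i|\le1$. It therefore contains the disc $D_y\subset F_y$ of radius $10$ centered at $o_y$. If $k=0$, we let $o_y$ be the velocity obtained from the single given assignment, and $D_y=F_y=\{o_y\}$.

If $k=n$, then $0\in D_y\subset K(y)$, and $W=0$ works. From now on $k<n$.

For $y\in\Omega$, $\delta\in(0,1]$ and $j\in\{0,1,2,3\}$, consider the assignments of depth $m_{k+1}+3j$ on $(0,y;1,\delta)$ with $|v(0)|\le R$ and $|\lambda(1)|\le1$. Let $G_j(y,\delta)$ be the set of their pairs $(v(y),\lambda(\delta))$. These sets are convex and decrease with $j$. For every $\delta$, each point of $D_y$ is the velocity of a pair in $G_3(y,\delta)$. Every pair $(w,\mu)\in G_0(y,\delta)$ satisfies
\begin{equation}\label{eq:size}
|w|\le R+2,\qquad -2\le\mu\le2h(\delta)^2.
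\end{equation}

Let $(w,\mu)\in G_j(y,\delta)$ with $j\ge1$. Appending a scale $\delta'$ gives a pair
\begin{equation}\label{eq:scale}
(w,\mu')\in G_{j-1}(y,\delta')\qquad\textrm{with}\qquad|\mu'-\mu|\le h(\delta/\delta')^2.
\end{equation}
Appending a point $y'\in\Omega$ and scales $\delta',\rho\le1$, with $\rho\ge|y-y'|$, gives $(w',\mu')\in G_{j-1}(y',\delta')$ and a rate $\bar\mu$ such that
\begin{equation}\label{eq:move}
|w'-w-\bar\mu(y'-y)|\le\rho,\qquad|\mu-\bar\mu|\le h(\rho/\delta)^2,\qquad|\mu'-\bar\mu|\le h(\rho/\delta')^2.
\end{equation}
Since $|\bar\mu|\le2h(\rho)^2$, we have in particular $|w'-w|\le C\rho^{3/4}$.

\step{Step 2: where the discs vary continuously.}
Let $P_y$ and $\Pi_y$ be the orthogonal projections onto $T_y$ and $F_y$, and put $P_y^\perp=I-P_y$. Choose $\epsilon_0>0$ smaller than the distance between any two points of $E$, and define
\begin{align*}
\tau(y)&=\sup\{\dist(w,F_y):(w,\mu)\in G_1(y,\delta)\textrm{ for some }\mu,\delta\},\\
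\sigma_0(y)&=\max\Big\{\epsilon_0,\ \inf_{z\in\Omega}\big(|y-z|+\tau(z)^{4/3}\big)\Big\}.
\end{align*}
We claim that if $\rho\ge\max\{\sigma_0(y),|y-y'|\}$, then
\begin{equation}\label{eq:holder}
\dist(w,F_y)+|P_y-P_{y'}|+|\Pi_yv-\Pi_{y'}v|\le C\rho^{3/4}
\end{equation}
for every velocity $w$ of a pair in some $G_2(y',\delta)$ and every $|v|\le3$.

To see this, choose $z$ with $|y-z|+\tau(z)^{4/3}\le2\rho$. By \eqref{eq:move}, every such $w$ lies within $C\rho^{3/4}$ of $F_z$. This applies to the whole disc $D_{y'}$. Since $F_{y'}$ and $F_z$ have the same dimension, it follows that $|P_{y'}-P_z|\le C\rho^{3/4}$, and $|\Pi_{y'}v-\Pi_zv|\le C\rho^{3/4}$ for $|v|\le R+2$. The same holds with $y$ in place of $y'$, and \eqref{eq:holder} follows.

\step{Step 3: the tangential component.}
Fix a small $\kappa=\kappa(n)\le1/2$. We require that, for all $s\le\kappa$,
\begin{equation}\label{eq:kappa}
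(R+2nh(s)^2)(1+4h(s)^2)\,s\le1,\qquad 4R(4R+40)(1+4h(s)^2)\,s\le s^{3/4};
\end{equation}
one more requirement appears below. Put $\sigma=\min\{\sigma_0,\kappa\}$, a positive $1$-Lipschitz function. We construct points $f_y\in F_y$ with $|f_y-o_y|\le5$ such that
\begin{equation}\label{eq:tang}
|f_y-f_{y'}|\le C\rho^{3/4}\quad\textrm{and}\quad|P_y(f_y-f_{y'})|\le C\rho\qquad\textrm{if }\rho\ge\max\{\sigma(y),|y-y'|\}.
\end{equation}

Let $r_i=2^{-i}\kappa$. For each $i\ge0$, take a finite smooth partition of unity $\{\chi_z\}$ on $\Omega$, indexed by points $z\in\Omega$, with $\chi_z$ supported in $\B_{r_i}(z)$ and $\sum_z|\nabla\chi_z|\le C/r_i$. Define
$$Y_{-1}=0,\qquad Y_i(y)=\sum_z\chi_z(y)\,\Pi_zY_{i-1}(y).$$
Then $|Y_0|\le2$. Fix $y$, and consider only indices $i$ with $r_i\ge\sigma_0(y)$. As long as $|Y_{i-1}(y)|\le3$, estimate \eqref{eq:holder} gives $|Y_i(y)-\Pi_yY_{i-1}(y)|\le Cr_i^{3/4}$. Hence
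$$\dist(Y_i(y),F_y)\le Cr_i^{3/4},\qquad\textrm{and}\qquad|Y_i(y)-Y_{i-1}(y)|\le Cr_i^{3/4}\quad\textrm{for }i\ge1.$$
These constants do not depend on $\kappa$, so for small $\kappa$ the bound $|Y_i(y)|\le3$ persists. This fixes $\kappa$, and later constants may depend on it. In particular, \eqref{eq:holder} now holds with $\sigma$ in place of $\sigma_0$, since it is trivial for $\rho\ge\kappa$.

For $i\ge1$ and $|z-y|\le r_i$, put $\eta_z=\Pi_zY_{i-1}(y)-Y_{i-1}(y)$. This vector is orthogonal to $T_z$ and has norm at most $Cr_i^{3/4}$, so $|P_y\eta_z|\le Cr_i^{3/2}$. At the point $y$ we have
$$Y_i-Y_{i-1}=\sum_z\chi_z\eta_z,\qquad DY_i=\sum_z\chi_zP_z\,DY_{i-1}+\sum_z\eta_z\otimes\nabla\chi_z.$$
The first identity gives $|P_y(Y_i-Y_{i-1})|\le Cr_i^{3/2}$. The second gives $|DY_i|\le|DY_{i-1}|+Cr_i^{-1/4}$, and so $|DY_i|\le Cr_i^{-1/4}$. It then gives
$$|P_yDY_i|\le|P_yDY_{i-1}|+Cr_i^{1/2},\qquad\textrm{and so}\qquad|P_yDY_i|\le C.$$

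Let $i(y)$ be the largest index with $r_i\ge\sigma(y)$, and set $f_y=\Pi_yY_{i(y)}(y)$. Then $|f_y-o_y|\le5$. Estimate \eqref{eq:tang} is trivial when $\rho\ge\kappa/2$. Otherwise choose $i$ with $2\rho\le r_i<4\rho$, so that $\sigma_0\le r_i$ on the segment $[y,y']$. Summing the increments gives
$$|f_y-Y_i(y)|\le C\rho^{3/4},\qquad|P_y(f_y-Y_i(y))|\le C\rho^{3/2},$$
and likewise at $y'$. Integrating $DY_i$ along the segment, on which the projections vary by at most $C\rho^{3/4}$, yields \eqref{eq:tang}.

\step{Step 4: the rates.}
Call $a=(y,\delta)$ a {\em site} if $y\in\Omega$ and $\sigma(y)\le\delta\le\kappa$. For a site, define the convex sets
$$H_j(a)=\{(w,\mu)\in G_j(y,\delta):P_y(w-f_y)=0\}.$$
Each contains a pair with velocity $f_y$. By \eqref{eq:holder}, velocities in $H_2(a)$ satisfy $|w-f_y|\le C\delta^{3/4}$.

Any pair $(w,\mu)\in G_j(y,\delta)$ can be {\em straightened} to a pair in $H_j(a)$. If $p=P_y(w-f_y)$ is nonzero, we take the convex combination that gives weight $\phi=|p|/(1+|p|)$ to a pair with velocity $f_y-p/|p|\in D_y$. This multiplies $P_y^\perp(w-f_y)$ by $1-\phi$ and changes the rate by at most $4\phi h(\delta)^2$.

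For sites $a=(y,\delta)$ and $b=(y',\delta')$, put
$$d(a,b)=\log\frac{(\delta+\delta'+|y-y'|)^2}{\delta\delta'},\qquad\rho=\max\{\delta,\delta',|y-y'|\}.$$
The function $d$ is symmetric and exceeds $1$. It satisfies the triangle inequality, because
$$(\delta+\delta''+|y-y''|)\,\delta'\le(\delta+\delta'+|y-y'|)(\delta'+\delta''+|y'-y''|).$$
Moreover $h(\rho/\delta)$ and $h(\rho/\delta')$ are at most $2d$, where $d=d(a,b)$. We claim that for $j\in\{2,3\}$, every $(w,\mu)\in H_j(a)$ admits $(w',\mu')\in H_{j-1}(b)$ with
\begin{equation}\label{eq:Hmove}
|\mu'-\mu|\le Cd^2,\qquad|P_{y'}^\perp(w'-w-\mu(y'-y))|\le Cd^2\rho.
\end{equation}
Indeed, \eqref{eq:move} provides a pair in $G_{j-1}(y',\delta')$ with these bounds. By \eqref{eq:tang}, its velocity is within $C\rho^{3/4}$ of $f_{y'}$, so straightening it uses a weight $\phi\le C\rho^{3/4}$. The normal component then changes by at most $C\rho^{3/2}$. The rate changes by at most $C\rho^{3/4}(h(\rho)+h(\rho/\delta'))^2\le Cd^2$.

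Let $I(a)$ be the set of values of $\sqrt{\mu+3}$ on $H_2(a)$, which is an interval. Let $\pi(a)\in I(a)$ be a value attained on $H_3(a)$. By \eqref{eq:Hmove}, there is a constant $C'$ with $\inf I(a)\le\pi(b)+C'd(a,b)$ for all sites $a,b$. Therefore the function
$$\varphi(a)=\inf_b\,\{\pi(b)+C'd(a,b)\}$$
lies between $\inf I(a)$ and $\pi(a)+C'\log4$, and it satisfies $|\varphi(a)-\varphi(b)|\le C'd(a,b)$. Choose $(w_a,\mu_a)\in H_2(a)$ so that $q_a:=\sqrt{\mu_a+3}$ is within $C$ of $\varphi(a)$. Then $q_a\ge1$ and
\begin{equation}\label{eq:profile}
|q_a-q_b|\le Cd,\qquad|\mu_a-\mu_b|\le Cd^2q_a.
\end{equation}

\step{Step 5: the stopping scale.}
Let $\Lambda$ be a large constant, fixed below. Call a site $a=(y,\delta)$ {\em wide} if some $(w,\mu)\in H_1(a)$ satisfies
$$|w-w_a|\ge\Lambda\delta\,(q_a+|\mu-\mu_a|).$$
Let $\delta^*(y)$ be the supremum of $\sigma(y)$ and of all $\delta$ for which $(y,\delta)$ is a wide site. Put
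$$s(y)=\inf_{z\in\Omega}\{\delta^*(z)+|y-z|\}.$$
This function is $1$-Lipschitz, and $\sigma\le s\le\delta^*\le\kappa$. Fix $y$, and write $s=s(y)$ and $a=(y,s)$.

We first show that a new direction becomes available at $a$. Precisely, if $s>\epsilon_0$, there are $\omega\perp T_y$ and $\nu\in\R$ with
\begin{equation}\label{eq:free}
(w_a+\omega,\mu_a+\nu)\in H_0(a),\qquad|\omega|=4Rs,\qquad|\nu|\le1.
\end{equation}
By convexity, it suffices to find $(w,\mu)\in H_0(a)$ with $|w-w_a|\ge4Rs(1+|\mu-\mu_a|)$.

Suppose that $\delta^*(y)>\sigma(y)$. Then some site $b=(y,\delta)$ with $\delta\ge s/2$ is wide. Moving along a segment in $H_1(b)$, we find a pair $(w,\mu)$ with $|w-w_b|=\Lambda\delta q_b$ and $|\mu-\mu_b|\le q_b$. Apply \eqref{eq:scale} to this pair and to $(w_b,\mu_b)$. We obtain two pairs in $H_0(a)$ whose rates, by \eqref{eq:profile}, are within $Cd^2q_a$ of $\mu_a$, where $d=d(a,b)$. One of the two velocities is at distance at least $\Lambda\delta q_b/2\ge\Lambda\delta q_a/(Cd)$ from $w_a$. For that pair,
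$$\frac{|w-w_a|}{1+|\mu-\mu_a|}\ge\frac{\Lambda\delta}{Cd^3}\ge\frac{\Lambda s}{C},$$
since $d\le Ch(\delta/s)$. The constants here do not depend on $\Lambda$, and we fix $\Lambda$ so that the right side is at least $4Rs$.

Suppose instead that $\delta^*(y)=\sigma(y)$. Then $s=\sigma(y)>\epsilon_0$, and so $\tau(y)\ge s^{3/4}$. By \eqref{eq:scale}, some velocity in $G_0(y,s)$ is at distance at least $s^{3/4}/2$ from $F_y$. Straightening it, with $|p|\le R+9$, gives a velocity in $H_0(a)$ at distance at least $s^{3/4}/(2R+20)$ from $f_y$. Either this velocity or $f_y$ is at distance at least $s^{3/4}/(4R+40)$ from $w_a$. Now \eqref{eq:size} and \eqref{eq:kappa} give the required inequality. This proves \eqref{eq:free}.

Next we compare the affine maps
$$A_y(x)=w_a+\mu_aP_y^\perp(x-y)$$
at neighboring points. Let $|y'-y|\le s/2$ and $a'=(y',s(y'))$. We claim that, for $x\in\B_s(y)$,
\begin{equation}\label{eq:compare}
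|P_y(A_{y'}(x)-A_y(x))|\le Cs,\qquad|P_y^\perp(A_{y'}(x)-A_y(x))|\le Cq_as.
\end{equation}
This is trivial if $3s>\kappa$. Otherwise choose $z$ with $\delta^*(z)+|y-z|\le2s$. Then $b=(z,3s)$ is a site that is not wide, and the values of $d$ among $a,a',b$ are bounded. Move $(w_a,\mu_a)$ to $H_1(b)$ by \eqref{eq:Hmove}. The new rate is within $Cq_a$ of $\mu_b$, so the new velocity is within $Cq_as$ of $w_b$. Hence
$$|P_z^\perp(w_b-w_a-\mu_a(z-y))|\le Cq_as.$$
The same holds for $a'$. Subtracting and using \eqref{eq:profile}, we get
$$|P_z^\perp(w_{a'}-w_a-\mu_a(y'-y))|\le Cq_as.$$
The vectors $w_{a'}-w_a$, $\mu_a(x-y)$, $\mu_a(y'-y)$ and $\mu_{a'}(x-y')$ have norm at most $Cs^{3/4}$. By \eqref{eq:holder}, interchanging $P_y$, $P_{y'}$ and $P_z$ on them costs at most $Cs^{3/2}$. Together with $|\mu_{a'}-\mu_a|\le Cq_a$, this gives the second estimate in \eqref{eq:compare}. The first follows from \eqref{eq:tang}, because
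$$P_y(w_{a'}-w_a)=(P_y-P_{y'})(w_{a'}-f_{y'})+P_y(f_{y'}-f_y).$$

\step{Step 6: local solutions.}
For $y\in\B_{1/4}$, we construct a smooth map $W_y$ on $\B_{s/4}(y)$ such that $A_y+W_y$ is a selection of $K$ on $E\cap\B_{s/4}(y)$, and $W_y$ satisfies \eqref{eq:goal} with $\ell=s$ and some constant $C$.

Let $u_1,\dots,u_k$ be an orthonormal basis of $T_y$. To the $2k$ points $\xi=\pm ks\,u_i$ attach the weights
$$\beta_\xi(x)=\frac1{2k}\Big(1\pm\frac{\ip{x-y}{u_i}}{s}\Big).$$
If $k=0$, take the single point $\xi=0$ with weight $1$. On $\B_s(y)$ the weights are nonnegative, sum to one, and satisfy $\sum_\xi\beta_\xi(x)\xi=P_y(x-y)$. Thus $A_y$ is an average of dilations:
\begin{equation}\label{eq:average}
A_y(x)=\sum_\xi\beta_\xi(x)\big[w_a-\mu_a\xi+\mu_a(x-y)\big].
\end{equation}

Take $\omega,\nu$ from \eqref{eq:free} if $s>\epsilon_0$, and $\omega=0$, $\nu=0$ otherwise. Put $\phi=(R+n|\mu_a|)s/5$, which is at most $1/2$ by \eqref{eq:kappa}. By convexity, $G_0(y,s)$ contains pairs with all the velocities
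$$(1-\phi)(w_a+c\,\omega)+\phi(f_y+g),\qquad c\in[0,1],\quad g\in T_y,\quad|g|\le5.$$
By \eqref{eq:size} and \eqref{eq:kappa}, their rates are within $1$ of $\mu_a+\nu/2$. Set
$$v_\xi=w_a+\phi(f_y-w_a)+\tfrac12(1-\phi)\omega-\mu_a\xi,\qquad\textrm{so that}\qquad|v_\xi-(w_a-\mu_a\xi)|\le Cs.$$

If $s>\epsilon_0$, these velocities include a $(k+1)$-disc of radius $Rs$ centered at $v_\xi$. The induction hypothesis on $\B_s(y)$ then gives $W_\xi$, satisfying \eqref{eq:goal} with $\ell=s$ and the constant $C_{k+1}$, such that
$$V_\xi(x)=v_\xi+(\mu_a+\nu/2)(x-y)+W_\xi(x)$$
is a selection of $K$ on $E\cap\B_{s/4}(y)$. If $s\le\epsilon_0$, this set has at most one point. Appending that point to the assignment with velocity $v_\xi$ shows that a constant $W_\xi$ with $|W_\xi|\le2s$ works.

In both cases, set $W_y=\sum_\xi\beta_\xi V_\xi-A_y$. The selection property follows from convexity of $K$. Each $V_\xi$ differs from the corresponding bracket in \eqref{eq:average} by a map satisfying \eqref{eq:goal} with $\ell=s$ and a constant $C$. Since $|\nabla\beta_\xi|\le1/s$, the same is true of $W_y$.

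\step{Step 7: gluing.}
The function $s(\cdot)$ is positive and $1$-Lipschitz. A Whitney covering therefore gives a finite smooth partition of unity $\{\zeta_y\}$ on $\B_{1/4}$, indexed by points $y\in\B_{1/4}$, with the following properties: $\zeta_y$ is supported in $\B_{s(y)/5}(y)$, the supports have bounded overlap, and $|\nabla\zeta_y|\le C/s(y)$. Define
$$W=\sum_y\zeta_y\,(A_y+W_y).$$
By convexity, $W(x)\in K(x)$ for all $x\in E$.

Fix $x$ and an index $y$ whose support contains $x$, and keep the notation $a$ and $s$ of Step 5. Every other such index $y'$ satisfies $|y'-y|\le s/2$. Let $u$ be a unit vector and put $\vartheta=|P_y^\perp u|$. Then
\begin{align*}
\ip{DW(x)u}{u}={}&\sum_{y'}\zeta_{y'}(x)\Big(\mu_{a'}|P_{y'}^\perp u|^2+\ip{DW_{y'}(x)u}{u}\Big)\\
&+\sum_{y'}\ip{\nabla\zeta_{y'}(x)}{u}\,\ip{A_{y'}(x)-A_y(x)+W_{y'}(x)}{u}.
\end{align*}
By \eqref{eq:size}, \eqref{eq:holder} and \eqref{eq:profile}, the first sum is at least $(q_a^2-Cq_a)\vartheta^2-C$. By \eqref{eq:compare}, the second is at least $-Cq_a\vartheta-C$. Since $\vartheta\le1$, we conclude that
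$$\ip{DW(x)u}{u}\ge(q_a\vartheta)^2-Cq_a\vartheta-C,$$
and the right side is bounded below by a constant depending only on $n$.

It remains to check the first two bounds in \eqref{eq:goal}. On its domain, each map $A_y+W_y$ is within $Cs(y)^{3/4}$ of $f_y$, and its $3/4$-H\"older constant is at most $C$. With \eqref{eq:tang}, this gives $|W(x)-f_x|\le Cs(x)^{3/4}$, so $W$ is bounded. Let $\rho=|x-x'|$. If $\rho\ge s(x)/100$, the H\"older bound follows from \eqref{eq:tang}. If $\rho<s(x)/100$, both points lie in the domain of every local map that is active at either of them. The local maps then contribute at most $C\rho^{3/4}$ to $|W(x)-W(x')|$, and the variation of the weights contributes at most $C(\rho/s(x))\,s(x)^{3/4}\le C\rho^{3/4}$.
\end{proof}

Combining the two preceding results produces the vector field.

\begin{theorem}[Monotone selection]\label{thm:field}
Suppose that Assumption~\ref{ass} holds and let $\epsilon>0$. For all small $r>0$, there is a H\"older continuous map $V\colon\B_r\to\R^n$ such that, for all $x,y\in\B_r$,
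$$V(x)\in K(x),\qquad|V(x)-x|\le\epsilon r,\qquad\ip{V(x)-V(y)}{x-y}\ge(1-\epsilon)|x-y|^2.$$
\end{theorem}
\begin{proof}
Put $t=4r$. By Lemma~\ref{lem:depth}, Theorem~\ref{thm:sel} applies with $k=0$, $x_0=v_0=0$, $\ell=t$ and $\lambda_0=\lambda_t$. Take $r$ so small that $4C_0\le\epsilon\lambda_t$. For each finite set $E\subset\B_r$, the map $V(x)=x+W(x)/\lambda_t$ satisfies the two inequalities and has a H\"older constant independent of $E$. Since $K(x)$ is a cone, it also satisfies $V(x)\in K(x)$ on $E$.

The maps obeying the two inequalities and this H\"older bound form a compact set in the uniform norm. Each condition $V(x)\in K(x)$ is closed. The finite intersection property completes the proof.
\end{proof}

The map $V$ cannot in general be Lipschitz. Let $K$ consist of the tangent spaces of a planar stratification that includes the origin and the curves $x_2=0$ and $x_2=e^{-1/x_1}$ for $x_1>0$. Strong monotonicity forces the second component of $V$ to be of order at least $x_2/x_1$ on the upper curve, while it vanishes on the lower one.

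\subsection{Instability}
We can now prove the main theorem.

\begin{theorem}[Instability]\label{thm:main}
Let $U\colon\R^n\to\R$ be definable and locally Lipschitz with $U(0)=0$, and let $Q$ be a closed definable set containing $0$. Let $L>0$ be a Lipschitz constant of $U$ on $\B_1$. There is $r\in(0,1)$ with the following property. If a motion $x\colon[0,T]\to Q$ has energy at most $-e<0$ and satisfies $|x(t)|<r$ for all $t$, then
$$T\le9(Lr)^{3/2}e^{-2}.$$
\end{theorem}
\begin{proof}
Take the partition of Theorem~\ref{thm:proj}. For $x$ in a manifold $M$ of the partition, put $K(x)=T_M(x)$ if $U(x)\ge0$, and
$$K(x)=\{v\in T_M(x):\ip{\nabla_MU(x)}{v}\le U(x)|v|\}\qquad\textrm{if }U(x)<0.$$
This map is definable and its values are closed convex cones. Let $\gamma$ be a definable curve tending to $0$. For small $t$, it lies in one manifold and $U\circ\gamma$ has constant sign. If that sign is negative, then $\log(-U\circ\gamma)\to-\infty$. By Lemma~\ref{lem:curves}, the derivative of this function dominates the integrable function $|\dot\gamma|$, which means that $\dot\gamma\in K(\gamma)$. Thus Assumption~\ref{ass} holds. Take $r<1$ and $V$ from Theorem~\ref{thm:field}, with $\epsilon=1/2$.

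Mollifications $V_\eta$ of $V$ satisfy $\ip{DV_\eta u}{u}\ge(1-\epsilon)|u|^2$ and converge uniformly to $V$ on the image of the motion. The product rule gives
$$\ip{V_\eta(x)}{\dot x}\Big|_{0+}^{T-}=\int_0^T\ip{DV_\eta(x)\dot x}{\dot x}\,dt+\int_{(0,T)}\ip{V_\eta(x)}{d\dot x}.$$
Let $\eta\to0$ and use \eqref{eq:motion}. Since $V$ is tangent to the partition, Theorem~\ref{thm:proj} shows that the reaction $\nu$ contributes nothing. We obtain
\begin{equation}\label{eq:virial}
2(1+\epsilon)\,r\,\|\dot x\|_\infty\ge(1-\epsilon)\int_0^T|\dot x|^2\,dt-\int_0^T\ip{\nabla_MU(x)}{V(x)}\,dt,
\end{equation}
where $M$ is the manifold containing $x(t)$.

Along the motion we have $U(x)\le-e$, and hence $|x|\ge e/L$ and $|\dot x|^2\le2Lr$. Since $K(0)=\{0\}$, strong monotonicity gives $|V(x)|\ge|x|/2$. By the definition of $K$,
$$-\ip{\nabla_MU(x)}{V(x)}\ge|U(x)|\,|V(x)|\ge\frac{e^2}{2L}.$$
Substituting into \eqref{eq:virial} gives $Te^2/(2L)\le3r\sqrt{2Lr}$, which implies the stated bound.
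\end{proof}

\begin{corollary}[Converse of the Lagrange--Dirichlet theorem at non-minima]
Let $U$ be a $C^1$ function definable in an o-minimal structure. Every critical point of $U$ that is not a local minimum is a Lyapunov unstable equilibrium of $\ddot x=-\nabla U(x)$.
\end{corollary}
\begin{proof}
We may assume that the critical point is $0$ and that $U(0)=0$. There are points with $U<0$ arbitrarily close to $0$. A solution starting at rest from such a point has constant negative energy, and it can be continued as long as it stays in $\B_r$. By Theorem~\ref{thm:main}, it reaches the sphere of radius $r$.
\end{proof}

If the structure contains the restricted analytic functions, Theorem~\ref{thm:main} also covers every real analytic kinetic energy. Indeed, by the Janet--Cartan theorem such a metric is locally induced by an analytic embedding into a Euclidean space. We take $Q$ to be the image of a small closed ball and extend $U$ by the nearest-point projection.

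The final statement concerns motions without a potential. These include billiard trajectories in $Q$, as well as geodesics when $Q$ is a smooth manifold.

\begin{corollary}[No trapping]
Let $Q$ be closed and definable, let $\bar x\in Q$, and let $\epsilon>0$. For all small $r$, every unit-speed motion in $Q$ with $U=0$ that stays in the open ball of radius $r$ around $\bar x$ has length at most $(2+\epsilon)r$. If $Q$ is compact, the diameters of its periodic unit-speed motions are bounded away from zero.
\end{corollary}
\begin{proof}
Translate $\bar x$ to the origin, and let $K$ consist of the tangent spaces of the partition in Theorem~\ref{thm:proj}. The derivation of \eqref{eq:virial}, with a small parameter $\epsilon'$, gives $(1-\epsilon')T\le2(1+\epsilon')r$. This proves the first claim. For the second, cover $Q$ by finitely many such balls and take a Lebesgue number of the cover.
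\end{proof}

\end{document}
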